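\documentclass{amsart}
\usepackage{amssymb, amsthm, enumerate, mathrsfs}
\usepackage{hyperref}

\newtheorem{definition}{Definition}[subsection]
\newtheorem{theorem}[definition]{Theorem}
\newtheorem{lemma}[definition]{Lemma}
\newtheorem{corollary}[definition]{Corollary}
\newtheorem{proposition}[definition]{Proposition}
\newtheorem*{theorem*}{Theorem}

\renewcommand{\AA}{\mathbf{A}}
\newcommand{\BB}{\mathbf{B}}
\newcommand{\CC}{\mathbf{C}}
\newcommand{\DD}{\mathbf{D}}
\newcommand{\FF}{\mathbf{F}}
\newcommand{\GG}{\mathbf{G}}
\newcommand{\PP}{\mathbf{P}}
\newcommand{\QQ}{\mathbf{Q}}
\newcommand{\ZZ}{\mathbf{Z}}
\newcommand{\kk}{\mathbf{k}}
\newcommand{\Qp}{\QQ_p}
\newcommand{\Zp}{\ZZ_p}
\newcommand{\Qb}{\overline{\QQ}}
\newcommand{\fp}{\mathfrak{p}}
\newcommand{\fpb}{\overline{\fp}}
\newcommand{\fP}{\mathfrak{P}}
\newcommand{\fO}{\mathfrak{O}}
\newcommand{\fH}{\mathfrak{H}}
\newcommand{\cC}{\mathcal{C}}
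\newcommand{\cE}{\mathcal{E}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cY}{\mathcal{Y}}
\newcommand{\cZ}{\mathcal{Z}}
\newcommand{\bw}{\mathbf{w}}
\newcommand{\sN}{\mathsf{N}}
\newcommand{\sD}{\mathsf{D}}
\newcommand{\cris}{\mathrm{cris}}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\SL}{SL}
\DeclareMathOperator{\Symp}{Sp}
\DeclareMathOperator{\Gal}{Gal}
\DeclareMathOperator{\Ind}{Ind}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Pic}{Pic}
\DeclareMathOperator{\Sel}{Sel}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\inv}{inv}
\DeclareMathOperator{\Fr}{Fr}

\begin{document}

\title[Tate--Shafarevich groups over imaginary quadratic fields]{Finiteness of Tate--Shafarevich groups for modular forms over imaginary quadratic fields}
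\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We consider a weight 2 newform twisted by a Gr\"ossencharacter of infinity-type $(-1,0)$ whose theta series has the inverse Nebentypus. We prove that the Bloch--Kato Selmer group is finite at every prime and zero at almost every prime, with no local hypotheses and no assumption on $p$-adic $L$-values.
\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

\subsection{The main result}

Fix a newform $f$ of weight 2 without complex multiplication, an imaginary quadratic field $K$, and a Gr\"ossencharacter $\psi$ of $K$ of infinity-type $(-1,0)$. Let $g_\psi$ be the weight 2 newform attached to $\psi$, and let $\varepsilon_f$, $\varepsilon_\psi$ be the Nebentypus characters of $f$ and $g_\psi$. Let $L$ be a number field containing $K$, the coefficients of $f$ and the values of $\psi$. For a prime $\fP \mid p$ of $L$, put $E = L_\fP$ and let $\cO$ be its ring of integers. With the conventions of Lei, Loeffler and Zerbes \cite{LLZ}, set
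\[ T_\psi = T_\cO(f)^*(\psi_\fP^{-1}), \qquad \Sel_\fP(f,\psi) = \Sel(K, T_\psi^\vee(1)), \]
where $T_\psi^\vee = \Hom_\cO(T_\psi, E/\cO)$. This is the discrete Bloch--Kato Selmer group of $V_E(f)(\psi)(1)$.

The main theorem of \cite{LLZ} shows that $\Sel_\fP(f,\psi)$ is finite if one of two $p$-adic $L$-functions is non-zero at $\psi$, a point outside both ranges of interpolation. It also requires that $p \ge 5$ be split in $K$ and prime to the levels, that $f$ be ordinary at $\fP$, and some further conditions at $p$. We prove the following.

\begin{theorem*}[Theorem \ref{thm:main}]
Suppose that $\varepsilon_f \varepsilon_\psi = 1$. Then the group
\[ \bigoplus_{\fP} \Sel_\fP(f,\psi), \]
where $\fP$ runs over all primes of $L$, is finite.
\end{theorem*}

Thus the whole Tate--Shafarevich group of the motive is finite, as Bloch and Kato \cite{BK} predict. The prime $p$ may be 2 or 3, inert or ramified in $K$, non-ordinary, or a divisor of the levels. The levels of $f$ and $g_\psi$ may have arbitrary common factors.

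For given $f$ and $K$, infinitely many $\psi$ satisfy $\varepsilon_f\varepsilon_\psi = 1$. For example, $f$ may come from any non-CM elliptic curve over $\QQ$, and $\psi$ may be any ring class twist of the Gr\"ossencharacter of a CM elliptic curve over $\QQ$.

Unlike finiteness, the vanishing of a Selmer group propagates along congruences. At split ordinary primes we therefore also obtain results for characters of infinity-type $(-a,0)$, $a \ge 1$, with no condition on their Nebentypus (Corollary \ref{cor:congruent}).

The theorem is expected to hold without the hypothesis $\varepsilon_f\varepsilon_\psi = 1$, and we have not proved this. That hypothesis is not needed in \cite{LLZ}, so our theorem does not contain theirs. We need it because Heegner points on $f$ and on $g_\psi$ must occur in mutually dual Galois characters (Proposition \ref{prop:heegner}).

\subsection{Relation to the work of Lei, Loeffler and Zerbes}

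The Euler system of \cite{LLZ} gives a bound only if its bottom class is non-zero in $p$-adic cohomology, and this is the role of the $p$-adic $L$-values there. We use a different source of cohomology classes, obtained in three steps.

First, to a pair of points on the abelian varieties of $f$ and $g_\psi$ we attach a \emph{symbol}, which refines the cup product of their Kummer classes at all $\fP$ simultaneously. Divisors of suitable functions on modular curves have trivial symbol.

Second, we show that one integer kills the symbols of a large family of pairs of CM points (Theorem \ref{thm:annihilator}). The relations from the first step make the group of these symbols finitely generated. If this group were infinite, we would obtain a Siegel cusp form which is a theta lift from a quaternion algebra ramified only at $\infty$. We use only CM points which are ordinary at the bad primes, and this is what allows us to avoid local hypotheses.

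Third, we apply a derivative operator to the trivializations of these symbols along ring class extensions. The resulting classes are ramified at a single prime, where they are given by the product of two Heegner points (Theorem \ref{thm:derivative}). Global duality then bounds the Selmer group.

\subsection{Relations to other work}

The method of \cite{LLZ} has been developed further by Kings, Loeffler and Zerbes \cite{KLZ}, and at non-ordinary and inert primes by B\"uy\"ukboduk and Lei \cite{BL1, BL2}. For recent results at critical points, see Burungale and Sangiovanni Vincentelli \cite{BSV}. As far as we know, at the non-critical point considered here these methods still need a $p$-adic non-vanishing assumption. Unconditional results in motivic weight zero are known for adjoint representations, starting with Flach \cite{Flach}; see \cite{NT, AHTW}.

Our zero-cycles are Kudla's special cycles \cite{Kudla}, and the idea of studying their generating series by restriction to special divisors is due to W.~Zhang \cite{Zhang}. Convergence theorems for such series were proved by Bruinier and Raum \cite{BR} and by Pollack \cite{Pollack}. Our series is only available at one cusp, and we also need an integral statement, so we give direct proofs. They adapt the inductions of Aoki \cite{Aoki} and Pollack. The derivative construction is modelled on Kolyvagin's \cite{Kolyvagin}, and the final duality argument on those of Kolyvagin and Flach. The non-triviality of our Heegner points is proved by Cornut's method \cite{Cornut}.

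\section{Symbols}

In this section we define symbols, and give a criterion for the divisor of a function to have trivial symbol.

\subsection{Setup}

Write $f_1 = f$ and $f_2 = g_\psi$, with characters $\varepsilon_1$, $\varepsilon_2$. We assume throughout that $\varepsilon_1\varepsilon_2 = 1$. Fix an integer $N$ divisible by 24 and by both levels.

By the theorems of Eichler--Shimura and Manin--Drinfeld, there are abelian varieties $A_i/\QQ$ of dimension $[L:\QQ]$ with an action of $\fO_L$, and non-constant $\QQ$-morphisms
\[ \phi_i : X_1(N) \to A_i \]
which send every cusp to 0, and transform $T_q$ and $\langle q \rangle$ into $a_q(f_i)$ and $\varepsilon_i(q)$ for $q \nmid N$. The variety $A_2$ has potentially good reduction everywhere. At each prime, the reduction of $A_1$ is potentially good or potentially totally toric.

Let $T_i$ be the $\fP$-adic Tate module of $A_i$, so that $V_i = T_i[1/p] = V_E(f_i)^*$. Put $T = T_1 \otimes_\cO T_2$ and $V = T[1/p] = \Ind_K^\QQ T_\psi[1/p]$. The main theorem is unaffected by passing to an extension $L'/L$; when we do so, we replace $A_i$ by $\fO_{L'} \otimes_{\fO_L} A_i$.

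\begin{lemma}\label{lem:distinct}
For any $n \ge 1$ and any embeddings $\sigma_1, \sigma_2 : L \to \CC$, there are infinitely many primes $q \equiv 1 \bmod n$ with $\sigma_1 a_q(f_1) \ne \sigma_2 a_q(f_2)$.
\end{lemma}

\begin{proof}
Otherwise, by Chebotarev's theorem, the Galois representation of $\sigma_1 f$ would become reducible over $K(\mu_n)$. This is impossible for a non-CM form \cite{Ribet77}.
\end{proof}

\subsection{Definitions}

For each prime $v$, choose decomposition and inertia groups $G_v \supset I_v$. Put $(J_v, \BB_v) = (I_v, \Qp)$ for $v \ne p$, and $(J_p, \BB_p) = (G_p, \BB_\cris)$. Then $H^1_f(\QQ_v, -)$ is the kernel of the map to $H^1(J_v, - \otimes \BB_v)$. All cochains are continuous.

\begin{definition}
Let $\cH_\fP$ be the group of tuples $(z, (\gamma_v)_v)$, where $z \in Z^2(G_\QQ, T)$ and $\gamma_v \in C^1(J_v, V \otimes \BB_v)$ is given modulo coboundaries and satisfies $d\gamma_v = z$, modulo the tuples $(dc, (c)_v)$ with $c \in C^1(G_\QQ, T)$. Let $\cH = \prod_\fP \cH_\fP$.
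\end{definition}

For a finite $G_\QQ$-set $S$, let $T_i^S$ be the module of functions $S \to T_i$, with the action $(ga)(s) = g\,a(g^{-1}s)$. We form cup products using the pairing $\langle a, a' \rangle = \sum_s a(s) \otimes a'(s) \in T$.

Frobenius has no non-zero fixed vectors on $(V_i^S)^{I_v}$ for $v \ne p$, nor on $\DD_\cris(V_i^S)$. So $H^1_f(\QQ_v, V_i^S)$ is zero for $v \neq p$ and equals $H^1_e$ for $v = p$. Hence a cocycle $\kappa \in Z^1(G_v, T_1^S)$ with class in $H^1_f$ is the coboundary of a unique element $u_v(\kappa)$, which lies in $V_1^S$ if $v \ne p$ and in $V_1^S \otimes \BB_\cris^{\varphi = 1}$ if $v = p$. Kummer classes lie in $H^1_f$ at every prime \cite[\S 3]{BK}.

\begin{definition}
Let $x : S \to A_1(\Qb)$ and $y : S \to A_2(\Qb)$ be equivariant maps, with Kummer cocycles $\kappa_x$ and $\kappa_y$. The \emph{symbol} $\{x,y\}_S \in \cH$ is the element whose $\fP$-component is
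\[ \big( \kappa_x \cup \kappa_y,\ (u_v(\kappa_x) \cup \kappa_y)_v \big). \]
\end{definition}

Adding $da$ to $\kappa_x$, or $da'$ to $\kappa_y$, changes this by the tuple attached to $c = a \cup \kappa_y$, or to $c = -\kappa_x \cup a'$. So the symbol is well defined. It is $\fO_L$-bilinear. For a map $\pi : S' \to S$ we have the projection formula $\{x \circ \pi, y'\}_{S'} = \{x, \pi_* y'\}_S$, and likewise in the other variable.

For points over a number field $H$ we write $\{x,y\}_H$, taking $S = \Hom(H, \Qb)$. If a $\QQ$-variety has maps $\lambda_i$ to $A_i$, and $Z = \sum n_z [z]$ is a zero-cycle on it, we put
\[ \{Z\} = \sum n_z \{\lambda_1(z), \lambda_2(z)\}_{\QQ(z)}. \]
This is compatible with pushforward of cycles.

For a cocycle $\kappa$ with values in $T_1^S$, let $\cE_\kappa$ be the module $T \oplus T_2^S$ with the action $g(t,a) = (gt + \langle \kappa(g), ga \rangle, ga)$.

\begin{lemma}\label{lem:extension} \mbox{}
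\begin{enumerate}[(i)]
\item The $\fP$-component of $\{x,y\}_S$ vanishes if and only if $\kappa_y$ lifts to a class in $H^1(\QQ, \cE_{\kappa_x})$ which lies in $H^1_f$ at every prime. In particular, its vanishing does not depend on the choice of the $G_v$.
\item Let $\kappa \in Z^1(G_v, T_1^S)$ and $\kappa' \in Z^1(G_v, T_2^S)$ have classes in $H^1_f$. Then there is $c \in C^1(G_v, V)$ such that $dc = \kappa \cup \kappa'$ and $c - u_v(\kappa) \cup \kappa'$ is a coboundary in $C^1(J_v, V \otimes \BB_v)$.
\end{enumerate}
\end{lemma}

\begin{proof}
A cochain $(-c, \kappa')$ with values in $\cE_\kappa$ is a cocycle exactly when $dc = \kappa \cup \kappa'$. The map $(t,a) \mapsto (t + \langle u_v(\kappa), a \rangle, a)$ is a $G_v$-isomorphism from $\cE_\kappa \otimes \BB_v$ to the split extension. So this cocycle lies in $H^1_f$ at $v$ exactly when $c - u_v(\kappa) \cup \kappa'$ is a coboundary on $J_v$. This proves (i).

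For (ii), take $c = u_v(\kappa) \cup \kappa'$ if $v \ne p$. If $v = p$, then $\cE_\kappa[1/p]$ is de Rham, so its tangent space surjects onto that of $V_2^S$. The class of $\kappa'$ is in the image of the Bloch--Kato exponential, so it lifts to $H^1_f(\Qp, \cE_\kappa[1/p])$.
\end{proof}

\subsection{A reciprocity law}

Let $v$ be a prime of potentially good reduction for $A_1$, and let $\bar A_i$ be the reductions over $\overline{\FF}_v$. Let $C$ be a connected smooth projective curve over $\Qb_v$, with maps $\lambda_i : C \to A_i$.

By a \emph{vertical component} $\Delta$ of $C$ we mean an irreducible component of the special fibre of some semistable model. We identify two of these if they define the same valuation $\ord_\Delta$, normalized by $\ord_\Delta(v) = 1$. Passing through the Jacobian of $\Delta$ gives a homomorphism
\[ [\Delta] = \lambda_{1*} \lambda_2^* : \bar A_2^\vee \to \bar A_1. \]
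It is zero if $\Delta$ is rational, or if either $\lambda_i$ is constant on $\Delta$. In particular it is zero for almost all $\Delta$.

For a $\QQ$-valued function $e$ on the vertical components, put $\partial(e; \lambda_1, \lambda_2) = \sum_\Delta e(\Delta) [\Delta]$. For a non-zero rational function $h$, let $\partial_v(h)$ be this sum for $e(\Delta) = \ord_\Delta(h)$.

Let $\pi : C' \to C$ be finite and let $\lambda_1' : C' \to A_1$. The trace $\pi_*\lambda_1'$ reduces on $\Delta$ to the sum of the traces from the components above $\Delta$. Hence
\begin{equation}\label{eq:projection}
\partial(e \circ \pi; \lambda_1', \lambda_2 \circ \pi) = \partial(e; \pi_* \lambda_1', \lambda_2),
\end{equation}
and the same holds with the two indices exchanged.

\begin{theorem}\label{thm:reciprocity}
Let $C$ be a smooth projective curve over $\QQ$ with maps $\lambda_i : C \to A_i$, and let $h \in \QQ(C)^\times$. Suppose that $\partial_v(h) = 0$ on every connected component of $C \otimes \Qb_v$, for every prime $v$ of potentially good reduction for $A_1$. Then $\{\dv h\} = 0$ in $\cH$.
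\end{theorem}

The proof uses flat cohomology, which plays no other part in the paper, so we defer it to Appendix \ref{app:reciprocity}.

\subsection{Functions on modular curves}

We regard the modular curve $X(n)$ over $\QQ(\mu_n)$ as a $\QQ$-scheme. Let $\cY_n = Y(n) \times_{\QQ(\mu_n)} Y(n)$. For $N \mid n$, it maps to $A_1 \times A_2$ by $(\phi_1, \phi_2)$. Its complex points, for the standard embedding of $\QQ(\mu_n)$, are $\Gamma(n)^2 \backslash \fH^2$.

For $w \in \GL_2^+(\QQ)$, let $\fH_w = \{(wz, z)\} \subset \fH^2$. Its quotient by the stabilizer of $w$ in $\Gamma(n)^2$ is a Hecke correspondence defined over $\QQ(\mu_n)$. We write $C_w$ for the smooth compactification of this curve.

\begin{proposition}\label{prop:hecke}
Let $h$ be a rational function on $C_w$, each of whose zeros and poles is a cusp or has ordinary reduction at all places dividing $N$. Then $\{\dv h\} = 0$.
\end{proposition}

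\begin{proof}
We check the hypothesis of Theorem \ref{thm:reciprocity}. By \eqref{eq:projection} we may pull back to a cover. So, increasing $n$, we may take the curve to be $X(n)$, with $\lambda_1(z) = \phi_1(wz)$ and $\lambda_2(z) = \phi_2(z)$.

Let $\mathcal{X}$ be the model of $X(n)$ over $\ZZ[\mu_n]$ given by Drinfeld level structures \cite{KatzMazur}, localized at a place above $v$. It is regular, and smooth outside the supersingular points. Let $\mathcal{V}$ be the vertical part of the divisor of $h$ on $\mathcal{X}$, and let $e(\Delta)$ be the valuation of a local equation of $\mathcal{V}$ at the centre of $\Delta$.

We claim that $e(\Delta) = \ord_\Delta(h)$ whenever $[\Delta] \ne 0$. This is clear unless the centre of $\Delta$ is a closed point. In that case $v \mid N$, since otherwise $\lambda_2$ extends to $\mathcal{X}$ and is constant on $\Delta$. The point is also supersingular, since a component lying over a smooth point is rational. The horizontal part of $\dv h$ avoids such points, which proves the claim. Thus $\partial_v(h) = \partial(e; \lambda_1, \lambda_2)$.

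Let $q$ be a large prime congruent to 1 modulo a sufficiently divisible multiple of $n$, and let $\pi_1, \pi_2$ be the two projections of the correspondence $T_q$ on $\mathcal{X}$. The components of the special fibre of $\mathcal{X}$ are labelled by the kernel of the level structure, and a $q$-isogeny preserves this kernel. So $\pi_1^* \mathcal{V} = \pi_2^* \mathcal{V}$, and $e \circ \pi_1 = e \circ \pi_2$. Computing $\partial(e \circ \pi_1; \lambda_1 \pi_1, \lambda_2 \pi_2)$ in two ways by \eqref{eq:projection} gives
\[ a_q(f_1) \circ \partial_v(h) = \partial_v(h) \circ a_q(f_2)^\vee. \]
Decompose the Tate modules according to the embeddings of $L$. Lemma \ref{lem:distinct} shows that every block of $\partial_v(h)$ is zero.
\end{proof}

\section{Symbols of CM points}

We now show that the symbols of a family of special zero-cycles generate a finite group.

\subsection{Definitions: special cycles}

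Let $W = M_2(\QQ)$, with the quadratic form $\det$ and the bilinear form $(w,w') = \det(w+w') - \det w - \det w'$. The group $\GG = \GL_2 \times_{\det} \GL_2$ acts by $w \mapsto g_1 w g_2^{-1}$, and $\cY_n$ is its Shimura variety of principal level $U(n)$.

A pair $\bw = (w_1, w_2)$ defines a binary form $Q_\bw = [\det w_1, (w_1,w_2), \det w_2]$. Suppose that $w_1, w_2$ are linearly independent and have positive determinant. Then $\fH_{w_1}$ and $\fH_{w_2}$ meet exactly when $Q_\bw$ is positive definite. In that case they meet transversally in one point $z_\bw$, which depends only on the span of $\bw$.

For a positive definite form $Q$, and a $U(n)$-invariant Schwartz function $\varphi$ on $W(\AA_f)^2$, Kudla's weighted cycle on $\cY_n$ is
\[ Z(Q, \varphi)_n = \sum_{\bw \in \Gamma(n)^2 \backslash W^2,\ Q_\bw = Q} \varphi(\bw)\, [z_\bw]. \]
It is a cycle on the $\QQ$-scheme $\cY_n$, and is compatible with pullback in $n$ and with the action of $\GG(\AA_f)$ \cite[\S 5]{Kudla}.

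\begin{definition}
We call $\mu \in M_2(\ZZ/N)^2$ \emph{admissible} if the discriminant of $Q_\mu$ is the square of a unit of $\ZZ/N$. Let $\varphi_\mu$ be the characteristic function of $\mu + N M_2(\hat\ZZ)^2$, and put $\{Q,\mu\} = \{Z(Q, \varphi_\mu)_N\}$. Let $\cZ \subseteq \cH$ be the subgroup generated by the $\{Q,\mu\}$ with $\mu$ admissible.
\end{definition}

From now on $\mu$ is always admissible. Since $8 \mid N$, all primes dividing $N$ split in the CM field of any point of $Z(Q,\varphi_\mu)_n$. These points are therefore ordinary at the places dividing $N$. We put $\{Q,\mu\} = 0$ if $Q$ is not positive definite. Changing $Q$ and $\mu$ by the same element of $\GL_2(\ZZ)$ does not change $\{Q,\mu\}$.

\subsection{Relations}

Write $\mathbf{e}(t) = e^{2\pi i t}$. Let $\omega$ denote the Weil representation at the finite places, and let rational matrices act on modular forms by $\gamma\Phi = \Phi|_2\gamma^{-1}$.

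We use the modularity of Hecke correspondences (\cite{KM}, \cite[Ch.~3]{YZZ}) in the following form. For a $U(n)$-invariant Schwartz function $\varphi'$ on $W(\AA_f)$, the series
\[ \Theta(\varphi') = \sum_{w' \in \Gamma(n)^2 \backslash W,\ \det w' > 0} \varphi'(w')\, [C_{w'}]\, \mathbf{e}(\tau \det w') \]
is a weight 2 cusp form with values in $\End(\operatorname{Jac} X(n)) \otimes \CC$, and $\gamma\Theta(\varphi') = \Theta(\omega(\gamma)\varphi')$ for $\gamma \in \SL_2(\ZZ)$.

Let $\SL_2$ act on functions of $(w_1,w_2)$ through the second variable. Since $M_2(\ZZ)$ is unimodular, for $\gamma \in \Gamma_0(N^2)$ we have $\omega(\gamma)\varphi_\mu = \varphi_{\gamma\mu}$, where $\gamma\mu$ is obtained by multiplying the second entry of $\mu$ by a unit. This unit is 1 if $\gamma \in \Gamma_1(N^2)$.

\begin{proposition}\label{prop:relations}
Fix $a \ge 1$, and let $k$ be a power of $j \in \{2,3\}$. There exist a free abelian group $\Lambda$ of finite rank, generated by elements
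\[ \mathsf{d}(\alpha, b_0, t, \mu) \qquad (\alpha \in k^{-1}\ZZ,\ \ b_0 \in \ZZ/k,\ \ t \in k^{-2}\ZZ_{>0}), \]
a homomorphism $\rho : \Lambda \to \cZ$, and a power $\delta$ of $j$, with the following properties.
\begin{enumerate}[(i)]
\item We have $\rho\, \mathsf{d}(\alpha,b_0,t,\mu) = \delta \sum \{[a,b,c], \mu\}$, the sum being over the integers $b, c$ with $b \equiv b_0 \bmod k$ and $a\alpha^2 + b\alpha + c = t$.
\item For $X = (\alpha,\beta) \in k^{-1}\ZZ^2$, the series
\[ \Theta_{X,\mu} = \sum_{t, b_0} \mathbf{e}(b_0\beta + a\alpha\beta)\, \mathsf{d}(\alpha,b_0,t,\mu)\, \mathbf{e}(t\tau) \]
is a weight 2 cusp form, and $\gamma\Theta_{X,\mu} = \Theta_{X\gamma^{-1}, \gamma\mu}$ for $\gamma \in \Gamma_0(N^2)$. Up to a $k$-th root of unity, $\Theta_{X,\mu}$ depends only on $\mu$ and on $X \bmod N$.
\end{enumerate}
\end{proposition}

\begin{proof}
Let $n = Nk^2$, and let $\delta$ be the degree of $\cY_n \to \cY_N$. It is a power of $j$, because $j \mid N$. Let $w$ run over representatives of the finitely many $\Gamma(n)^2$-orbits of integral matrices of determinant $a$. For each $w$, consider the divisor
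\[ \sum_{w'} \varphi_\mu(w, w' - \alpha w)\, \fH_{w'}, \]
where $\det w' = t$ and $(w, w' - \alpha w) \equiv b_0 \bmod k$. Its coefficients are a $U(n)$-invariant function of $w'$, so it descends to $\cY_n$. Let $\mathsf{d}(\alpha,b_0,t,\mu) \in \bigoplus_w \End(\operatorname{Jac} X(n))$ be the tuple of classes of these divisors, and let $\Lambda$ be the group generated by these tuples.

Since $\mu$ is admissible, no $w'$ occurring in the sum is proportional to $w$. So the divisor can be pulled back to the open part of $C_w$, and the pullback is supported on points which are ordinary at the places dividing $N$. The sum over $w$ of the images of these pullbacks is $\sum Z([a,b,c], \varphi_\mu)_n$, with $b,c$ as in (i). Its symbol is the right-hand side of (i).

To see that (i) defines a homomorphism, suppose that an integral combination of Hecke correspondences acts as zero on the Jacobian. By the see-saw principle it is linearly equivalent to a sum of fibres of the two projections. These can be taken over cusps, since Hecke correspondences preserve the cusps. So it is the divisor of a function on $\cY_n$, and Proposition \ref{prop:hecke} applies to the restriction of this function to $C_w$. The cusps contribute nothing to the symbol, as the $\phi_i$ vanish there.

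For (ii), the $w$-component of $\Theta_{X,\mu}$ is $\Theta(\varphi')$, where
\[ \varphi'(w') = \mathbf{e}\big(\beta (w,w') - a\alpha\beta\big)\, \varphi_\mu(w, w' - \alpha w). \]
This is the translate of $\varphi_\mu(w, \cdot)$ by the element $w \otimes X$ of the Heisenberg group, which $\omega(\gamma)$ conjugates into $w \otimes X\gamma^{-1}$. (This is the usual law for the values of a Jacobi form at torsion points; cf.~\cite[\S 1]{EZ}.) The last assertion is visible from the formula for $\varphi'$.
\end{proof}

We shall twice use the observation that the forms occurring in (i) satisfy
\begin{equation}\label{eq:disc}
4ac - b^2 = 4at - (b + 2a\alpha)^2 \le 4at.
\end{equation}

\subsection{Finite generation}

\begin{proposition}\label{prop:fg}
The group $\cZ$ is finitely generated.
\end{proposition}

\begin{proof}
Let $R = [\SL_2(\ZZ) : \Gamma_1(N^2)]/6$. We first show that, in Proposition \ref{prop:relations}, the generators with $t \le R$ span $\Lambda[1/j]$.

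If not, there are a prime $\ell \ne j$ and a homomorphism $\lambda : \Lambda \to \ZZ$ whose reduction modulo $\ell$ is non-zero and kills these generators. For fixed $\mu$, the forms $(\lambda\Theta_{X,\mu})^k$ make up a finite set, which is permuted by $\Gamma_1(N^2)$. Their $i$-th elementary symmetric function is a form of weight $2ki$ on $\Gamma_1(N^2)$ with algebraic integer coefficients. Modulo a prime above $\ell$ it vanishes to order greater than $kiR$, so it vanishes identically modulo that prime, by Sturm's bound \cite{Sturm}. Hence every $\lambda\Theta_{X,\mu}$ vanishes modulo that prime. Fourier inversion in $\beta$ now gives $\lambda \equiv 0 \bmod \ell$, a contradiction.

Let $\cZ_D$ be the subgroup generated by the $\{Q,\mu\}$ with $|\operatorname{disc} Q| \le D$. It is finitely generated, by reduction theory. Let $Q = [a,b,c]$ be a reduced form of discriminant $-D$, with $D > 16R^2$. Then $a \le \sqrt{D}$, so $4aR < D$.

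For $k > 4\sqrt{ac}$ we have $\rho\,\mathsf{d}(0,b,c,\mu) = \delta\{Q,\mu\}$. By the first step and \eqref{eq:disc}, a power of $j$ multiplies $\{Q,\mu\}$ into $\cZ_{D-1}$. This holds for both $j = 2$ and $j = 3$, so $\cZ_D = \cZ_{D-1}$.
\end{proof}

\subsection{Siegel modular forms}

Fix an embedding $L \subset \CC$ and an arbitrary $\fO_L$-linear map $\lambda : \cH \to \CC$. For a Schwartz function $\varphi$, define the formal series
\[ \Phi_\varphi \begin{pmatrix} \tau' & z \\ z & \tau \end{pmatrix} = \sum_{Q = [a,b,c] > 0} \frac{\lambda\{Z(Q,\varphi)_n\}}{[U(N) : U(n)]}\, \mathbf{e}(a\tau' + bz + c\tau), \]
extending linearly from integer-valued $\varphi$. It does not depend on $n$.

Let $\PP \subset \Symp_4$ be the Siegel parabolic. The formulae for the Weil representation give
\begin{equation}\label{eq:equivariance}
\gamma\Phi_\varphi = \Phi_{\omega(\gamma)\varphi}
\end{equation}
for $\gamma \in \PP(\QQ)$, as formal series. Let $\Phi_\mu = \Phi_{\varphi_\mu}$, and let $\pi_i$ be the unitary automorphic representation generated by $f_i$.

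\begin{proposition}\label{prop:siegel}
The series $\Phi_\mu$ is a Siegel cusp form of weight 2 for a congruence subgroup. At each $q \nmid N$ it is spherical, and is a Hecke eigenform with Satake parameter $1 \oplus (\pi_{1,q} \otimes \pi_{2,q})$ in $\operatorname{SO}_5(\CC)$.
\end{proposition}

\begin{proof}
\emph{Modularity.} The coefficients grow polynomially, by Lemma \ref{lem:growth} below, so $\Phi_\mu$ converges. Let $\Phi_{\mu,a}(\tau,z)$ be its $a$-th Fourier--Jacobi coefficient. Then
\[ \delta^{-1} \lambda\rho\,\Theta_{X,\mu}(\tau) = \mathbf{e}(a\alpha^2\tau + a\alpha\beta)\, \Phi_{\mu,a}(\tau, \alpha\tau + \beta). \]
So, for $\gamma \in \Gamma_0(N^2)$, Proposition \ref{prop:relations}(ii) says that $\gamma\Phi_{\mu,a}$ and $\Phi_{\gamma\mu,a}$ agree at all $z = \alpha\tau + \beta$ with $\alpha, \beta \in \ZZ[1/2]$. These points are dense, so the two functions are equal.

Thus \eqref{eq:equivariance} holds, on the span of the $\varphi_\mu$, for the group generated by $\PP(\ZZ)$ and this copy of $\Gamma_0(N^2)$. That group contains the root subgroups of level $N^2$. It therefore has finite index in $\Symp_4(\ZZ)$ \cite{Tits}, and is a congruence subgroup \cite{BMS}. Hence $\Phi_\mu$ is a modular form of congruence level.

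The group $\Symp_4(\AA_f)$ acts smoothly on such forms. So \eqref{eq:equivariance} extends to the closure of the group above, which contains $\PP(\hat\ZZ)$, and $\Symp_4(\ZZ_q)$ for $q \nmid N$.

\emph{Hecke action.} The cosets in $\Symp_4(\QQ_q)/\Symp_4(\ZZ_q)$ have representatives in $\PP(\ZZ[1/q])$, and the prime-to-$q$ components of these lie in $\PP(\hat\ZZ)$. So $t\Phi_\mu = \Phi_{\omega(t)\varphi_\mu}$ for every spherical Hecke operator $t$ at $q$.

By Rallis's commutation relation \cite{Rallis}, we have $\omega(t)\varphi_\mu = t'\varphi_\mu$, where $t \mapsto t'$ is the map to the spherical Hecke algebra of $\operatorname{SO}(W) = \GG/\mathbf{G}_m$ dual to $\operatorname{SO}_4 \subset \operatorname{SO}_5$. A double coset of $\GG(\QQ_q)$ acts on $Y_1(N)^2$ as a product of two Hecke correspondences. By bilinearity and the projection formula, it multiplies symbols by the product of the corresponding eigenvalues of $f_1$ and $f_2$. This gives the Satake parameter. Since $\varepsilon_1\varepsilon_2 = 1$, the parameter is self-dual, so it does not matter whether the Hecke operators are transposed.

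\emph{Cuspidality.} Suppose that some translate of $\Phi_\mu$ under $\prod_{v \mid N}\Symp_4(\ZZ_v)$ has non-zero image under Siegel's operator. Let $q \nmid N$ be congruent to 1 modulo the level. In weight $\kappa$, Zharkovskaya's relation \cite{Zharkovskaya} says that the parameter at $q$ then consists of $q^{\pm(\kappa - 2)}$ and an element of $\operatorname{SO}_3(\CC)$. Here $\kappa = 2$, so 1 is an eigenvalue of $\pi_{1,q} \otimes \pi_{2,q}$. This means that $a_q(f_1) = a_q(f_2)$ for all such $q$, contradicting Lemma \ref{lem:distinct}.
\end{proof}

\begin{proposition}\label{prop:vanishing}
We have $\Phi_\mu = 0$.
\end{proposition}

\begin{proof}
Suppose that the $Q$-th coefficient is non-zero. Then $Q$ is isotropic over $\QQ_v$ for all $v \mid N$. Choose an irreducible cuspidal representation $\Pi$ of $\Symp_4(\AA)$ such that the projection of $\Phi_\mu$ to $\Pi$ has non-zero $Q$-th coefficient. The partial standard $L$-function of $\Pi$ is
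\[ \zeta^{N}(s)\, L^{N}(s, \pi_1 \times \pi_2). \]
The second factor does not vanish at $s = 1$ \cite{Shahidi}, so the product has a pole there.

By the theorem of Kudla, Rallis and Soudry (\cite{KRS}, \cite[\S 7.2]{KR}), such a pole implies that $\Pi$ has a non-zero theta lift to $\operatorname{O}(W')$, for some 4-dimensional quadratic space $W'$ over $\QQ$ of square discriminant. Thus $W'$ is similar to the norm form of a quaternion algebra $B$. At every place $v$, either $\Pi_v$ or its dual is a quotient of the Weil representation on $\mathcal{S}(W'_v \times W'_v)$.

If $v \mid N$, the non-zero Fourier coefficient forces $W'_v$ to represent $Q$ or $-Q$. So $W'_v$ is isotropic, and $B_v$ is split.

If $v \nmid N\infty$, the Weil representation has a non-zero $\Symp_4(\ZZ_v)$-fixed vector. Suppose that $W'_v$ is anisotropic, and let $M$ be its lattice of vectors of integral norm. The fixed vector and its Fourier transform are both supported on $M^2$. So the vector is invariant under translation by $(M^\vee)^2$. Since $M^\vee \supsetneq M$, it is zero. Hence $B_v$ is split.

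It follows that $B$ is split at $\infty$, so $W'$ has signature $(2,2)$. A $\operatorname{U}(2)$-type of minimal degree in a quotient of the Weil representation occurs in the joint harmonics \cite{Howe}. For $\operatorname{O}(2,2)$, the highest weights $(k_1,k_2)$ occurring there satisfy $k_2 \le 1$ and $k_1 \ge -1$ \cite{KV}. But $\Pi_\infty$ is generated by a holomorphic vector of weight 2. So all of its types have $k_2 \ge 2$, and all types of its dual have $k_1 \le -2$. This is a contradiction.
\end{proof}

\subsection{A uniform annihilator}

\begin{theorem}\label{thm:annihilator}
There is an integer $m \ge 1$ with the following property. Let $H$ be a number field, and let $x, y \in Y_1(N)(H)$ have complex multiplication by the same order, whose discriminant is the square of a unit modulo $N$. Then
\[ m\, \{\phi_1(x), \phi_2(y)\}_H = 0 \quad \text{in } \cH. \]
\end{theorem}

\begin{proof}
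Since $\lambda$ was arbitrary, Proposition \ref{prop:vanishing} shows that $\cZ$ is torsion. By Proposition \ref{prop:fg}, it is finite.

Let $Z^*(Q,\mu)$ be the part of $Z(Q,\varphi_\mu)_N$ coming from \emph{primitive} pairs, meaning those which span a direct summand of $M_2(\ZZ)$. Sorting pairs by the saturation of their span gives
\[ Z(Q,\varphi_\mu)_N = \sum_\gamma Z^*(Q \circ \gamma^{-1}, \mu\gamma^{-1}), \]
where $\gamma$ runs over the integral matrices of determinant prime to $N$, modulo $\GL_2(\ZZ)$ on the left. By induction on the discriminant, $\{Z^*(Q,\mu)\} \in \cZ$.

Lift $(x,y)$ to $(z_1,z_2) \in \fH^2$. The integral matrices carrying $z_2$ to $z_1$, together with 0, form the lattice of homomorphisms between the two elliptic curves. Let $\bw$ be a basis. The two endomorphism rings are equal, so $Q = Q_\bw$ is a primitive form whose discriminant is that of the order. In particular $\mu = \bw \bmod N$ is admissible.

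We claim that every primitive $\bw' \equiv \mu$ with $Q_{\bw'} = Q$ lies in $U(N)\bw$. We check this over each $\ZZ_v$. After a change of basis, $\det w_1$ is a unit. Applying $(w_1 w_1'^{-1}, 1)$, we may assume that $w_1' = w_1$. The matrices $w_1^{-1}w_2$ and $w_1^{-1}w_2'$ are non-scalar modulo $v$, and have the same characteristic polynomial. Choosing a cyclic vector for each, the same one if $v \mid N$, we see that they are conjugate by some $\gamma \equiv 1 \bmod N$. Then $(w_1\gamma w_1^{-1}, \gamma)$ carries one pair to the other, which proves the claim.

So $Z^*(Q,\mu)$ is the image of a single zero-dimensional Shimura variety, for the multiplicative group of the CM field. By Shimura's reciprocity law it is a multiple of the closed point $z_\bw$. The multiplicity is at most the number of automorphisms of $Q$, so it is at most 12.

Therefore $\{Z^*(Q,\mu)\}$ is a multiple of $\{\phi_1(x), \phi_2(y)\}_{\QQ(x,y)}$ by a positive integer bounded in terms of $N$. The symbol over $H$ is a multiple of the one over $\QQ(x,y)$, and the theorem follows.
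\end{proof}

\section{Derivative classes}

We now apply Theorem \ref{thm:annihilator} to Heegner points for an auxiliary imaginary quadratic field, and obtain classes in the cohomology of quotients of $T$.

\subsection{Heegner points}

Choose a prime $r \equiv -1 \bmod N$ which is unramified in $L$, and let $F = \QQ(\sqrt{-r})$. Its discriminant is $-r \equiv 1 \bmod N$, and $F \ne K$. Let $\iota \in G_\QQ$ be complex conjugation.

For $d$ prime to $N$, let $\fO_d \subset F$ be the order of conductor $d$. Let $H_d$ be the class field of $F$ attached to
\[ U_d = \{u \in \hat\fO_d^\times : u \equiv 1 \bmod N\}. \]
It is Galois over $\QQ$, and contains $\QQ(\mu_N) \supset K$.

Fix an ideal $\mathfrak{N}$ with $\fO_1/\mathfrak{N} \cong \ZZ/N$, and a generator of the $\mathfrak{N}$-torsion of $\CC/\fO_1$. Its lift to the $N$-torsion of $\CC/\fO_d$ defines a point $x_d \in Y_1(N)(H_d)$. Theorem \ref{thm:annihilator} applies to any two conjugates of $x_d$.

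\begin{proposition}\label{prop:heegner}
After enlarging $L$, there exist a power $d$ of $r$ and a character $\chi : \Gal(H_d/F) \to \fO_L^\times$, with $\chi/\chi^\iota$ of order divisible by $r$, such that both points
\[ P_1 = \sum_t \chi(t)^{-1}\, t\phi_1(x_d), \qquad P_2 = \sum_t \chi(t)\, t\phi_2(x_d) \]
are non-torsion. The sums are over $t \in \Gal(H_d/F)$.
\end{proposition}

\begin{proof}
The degree $[H_1:F]$ is prime to $r$, so $\Gal(H_{r^\infty}/F) = G_0 \times \ZZ_r$ with $G_0$ finite of order prime to $r$. Let $G_{00} \subseteq G_0$ be the kernel of the map to $\varprojlim \Pic(\fO_{r^n})$. It acts on the $x_{r^n}$ through diamond operators. Since $\varepsilon_1\varepsilon_2 = 1$, it acts on $\phi_1(x_{r^n})$ and $\phi_2(x_{r^n})$ by mutually inverse characters.

Extend the first of these to a character $\chi_0$ of $G_0$, and adjoin its values to $L$. The prime $r$ is still unramified in $L$. Let $\gamma_n$ generate $\Gal(H_{r^n}/H_{r^{n-1}})$. We claim that for large $n$ the point
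\begin{equation}\label{eq:heegnersum}
\sum_{t \in G_0/G_{00}} \chi_0(t)^{-1} \big( \phi_1(t x_{r^n}) - \phi_1(t\gamma_n x_{r^n}) \big)
\end{equation}
is non-torsion.

Suppose not. Primes inert in $F$ have finite residue fields in $H_{r^\infty}$, so $A_1(H_{r^\infty})$ has finite torsion. Hence \eqref{eq:heegnersum} is constant for infinitely many $n$. By the Andr\'e--Oort theorem for products of modular curves \cite{Pila}, infinitely many of the tuples $(t x_{r^n}, t\gamma_n x_{r^n})_t$ lie on a special subvariety on which the corresponding sum is constant. This subvariety is a product of points and of curves $\{(w_1 z, \dots, w_i z)\}$, and the coordinate $x_{r^n}$ belongs to one of the curves.

Suppose that $t x_{r^n}$ or $t\gamma_n x_{r^n}$ is another coordinate of that curve. It is then cyclically isogenous to $x_{r^n}$, with degree $m_1$ independent of $n$. So $t$ or $t\gamma_n$ is, up to inversion, the class of an invertible ideal of $\fO_{r^n}$ of norm $m_1$. Along a subsequence, the prime-to-$r$ part $\mathfrak{a}$ of this ideal is constant. Its $r$-part has a generator in $\ZZ_r + r^n\fO_{F,r}$ of bounded valuation, and these generators tend to 1 in $F_r^\times/\QQ_r^\times$.

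Passing to the limit, $t^{\pm 1}$ is the class of $\mathfrak{a}$ in $\varprojlim\Pic(\fO_{r^n})$. As $t$ has finite order, a power of $\mathfrak{a}$ is generated by a rational number. Only $r$ ramifies in $F$, so $\mathfrak{a}$ itself is generated by a rational number, and $t \in G_{00}$. Thus the other coordinate is $\gamma_n x_{r^n}$. Moreover $r \mid m_1$, since $\gamma_n$ is non-trivial in $\Pic(\fO_{r^n})$.

Moving along the curve, we find that either $\phi_1(z)$ or $\phi_1(z) - \phi_1(wz)$ is constant, where $w$ is a primitive integral matrix with $r \mid \det w$. The first is false. The second gives a non-zero cusp form fixed by two distinct conjugates of $\SL_2(\ZZ_r)$, and hence by $\SL_2(\QQ_r)$, which is impossible. This proves the claim.

So for large $n$, the point $\phi_1(x_{r^n})$ has a non-zero $\chi_0\chi_1$-component for some character $\chi_1$ of $\ZZ_r$ of order $r^n$. All such $\chi_1$ are conjugate over $L$, so this holds for each of them. The same argument applies to $\phi_2$ and $\chi_0^{-1}$. Take $d = r^n$ and $\chi = \chi_0\chi_1$, noting that $\iota$ acts on $\ZZ_r$ by $-1$.
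\end{proof}

We fix these data, which do not depend on $\fP$, and let $m$ be as in Theorem \ref{thm:annihilator} for the enlarged field $L$. Put $H = H_d$ and $G = \Gal(H/\QQ)$.

Let $\tilde A_i$ be the extension of $A_i(\Qb)$ by $T_i$ obtained from $\varprojlim_{\times p} A_i(\Qb)$. Choose lifts $\tilde P_i(s) \in \tilde A_i$ of the points $sP_i$, for $s \in G$. Their coboundary is a Kummer cocycle $\kappa_i \in Z^1(G_\QQ, T_i^G)$. Finally, let $\epsilon$ be the quadratic character of $F$, and define
\[ [a,a'] = \sum_{s \in G} \epsilon(s)\, a(s) \otimes a'(s) \in T \qquad (a \in T_1^G,\ a' \in T_2^G). \]

\subsection{The classes and their local properties}

Let $\Sigma$ be the set of primes dividing $Nrp$. For each place of $H$ above $\Sigma$, the norm of a uniformizer lies in $\alpha U_d$ for some $\alpha \in F^\times$. Let $\mathcal{A}$ be a finite $\iota$-stable subset of $F^\times$ containing one such $\alpha$ for each place.

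\begin{definition}
A prime $\ell \notin \Sigma$ is a \emph{Kolyvagin prime of level $n$} if some arithmetic Frobenius element $\Fr$ at $\ell$ acts as $\iota$ on $H$, on $\mu_{p^n}$, on the $T_i/p^n$, and on the $p^n$-th roots of the elements of $\mathcal{A}$.
\end{definition}

Such a prime is inert in $F$. It satisfies $\ell \equiv -1$ modulo $N$ and modulo $p^n$, and $a_\ell(f_i) \in p^n\cO$.

\begin{theorem}\label{thm:derivative}
There is an integer $n_0 = n_0(\fP)$ with the following property. For each Kolyvagin prime $\ell$ of level $n > n_0$, there is a cocycle $\mathbf{c}_\ell \in Z^1(G_\QQ, T/p^{n-n_0})$ such that:
\begin{enumerate}[(i)]
\item $\mathbf{c}_\ell$ is unramified outside $\Sigma \cup \{\ell\}$;
\item at each $v \in \Sigma$, its class is in the image of $H^1_f(\QQ_v, T)$;
\item for a generator $\tau$ of tame inertia at $\ell$,
\[ \mathbf{c}_\ell(\tau) = -m \Fr^{-1} \big[ \kappa_1(\Fr^2), \kappa_2(\Fr^2) \big]. \]
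\end{enumerate}
\end{theorem}

\begin{proof}
\emph{The points.} We have $\Gal(H_{d\ell}/H) = \FF_{\ell^2}^\times/\FF_\ell^\times$. Let $H'/H$ be the subextension of degree $p^n$, and let $G' = \Gal(H'/\QQ)$. The image $\sigma$ of $\tau$ generates $\Gal(H'/H)$, and $G$ acts on this group through $\epsilon$. The elements of $\mathcal{A}$ are $p^n$-th powers modulo $\ell$, so all places above $\Sigma$ split completely in $H'/H$.

Define $P_i' \in A_i(H')$ as follows: in the formula for $P_i$, replace $x_d$ by $x_{d\ell}$, lift each $t$ to $H_{d\ell}$, and take the trace to $H'$. The conjugates of $x_{d\ell}$ over $H$ make up the divisor $T_\ell x_d$. They all reduce to the Frobenius image of $x_d$ at places above $\ell$, since $x_d$ is supersingular there. Hence
\[ \operatorname{Tr}_{H'/H} P_i' = a_\ell(f_i) P_i, \qquad s'P_i' \equiv \tfrac{\ell+1}{p^n} \Fr(sP_i) \]
for $s' \in G'$ above $s \in G$. The congruence is at the chosen place above $\ell$.

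\emph{The Kummer cocycles.} Reduction is bijective on $T_i$. So $s'P_i'$ has a unique lift $\tilde P_i'(s') \in \tilde A_i$ with the same reduction as $\frac{\ell+1}{p^n}\Fr \tilde P_i(s)$. By uniqueness, the cocycle $d\tilde P_i'$ vanishes on $I_\ell$.

Let $\sN$ denote summation over the fibres of $G' \to G$, and put
\[ e_i = \sN\tilde P_i' - a_\ell(f_i)\tilde P_i \in T_i^G. \]
On the reduction of $A_i$ we have $\Fr^2 - a_\ell(f_i)\Fr + \ell = 0$, and therefore $(\ell+1)\Fr - a_\ell(f_i) = \ell\Fr^{-1}(\Fr^2 - 1)$. It follows that
\begin{equation}\label{eq:ei}
e_i(s) = \ell \Fr^{-1}\big(\kappa_i(\Fr^2)(s)\big).
\end{equation}
Choose $\tilde e_i \in T_i^{G'}$ with $\sN\tilde e_i = e_i$, and put $\kappa_i' = d(\tilde P_i' - \tilde e_i)$. This is a Kummer cocycle for $P_i'$, and
\begin{equation}\label{eq:normalized}
\sN\kappa_i' = a_\ell(f_i)\,\kappa_i, \qquad \kappa_i'|_{I_\ell} = -d\tilde e_i.
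\end{equation}

\emph{The class.} Consider the equivariant pairing
\[ B(a,a') = \sum_{s' \in G'} \sum_{i=0}^{p^n-1} i\; a(s'\sigma^i) \otimes a'(s'). \]
Given a section $s \mapsto \tilde s$ of $G' \to G$, put $(\sD a)(s) = \sum_i i\, a(\tilde s\sigma^i)$. Then
\begin{equation}\label{eq:leibniz}
B(a,a') \equiv \langle \sD a, \sN a' \rangle - \langle \sN a, \sD a' \rangle \bmod p^n.
\end{equation}

By the projection formula and Theorem \ref{thm:annihilator}, $m$ kills $\sum_i i\,\{\sigma^i P_1', P_2'\}_{H'}$. So there is $c \in C^1(G_\QQ, T)$ with
\begin{equation}\label{eq:c}
dc = mB(\kappa_1' \cup \kappa_2'), \qquad c|_{J_v} = mB(u_v(\kappa_1') \cup \kappa_2') + \text{a coboundary}
\end{equation}
for all $v$. By \eqref{eq:normalized} and \eqref{eq:leibniz}, $dc \equiv 0 \bmod p^n$. We let $\mathbf{c}_\ell$ be the reduction of $c$. Property (i) holds because, for $v \notin \Sigma \cup \{\ell\}$, the module $V$ is unramified and $\kappa_2'$ vanishes on $I_v$.

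\emph{The prime $\ell$.} The element $u_\ell(\kappa_1') + \tilde e_1$ is fixed by $I_\ell$, and $I_\ell$ acts trivially on $V$. So \eqref{eq:normalized} and \eqref{eq:c} give $c(\tau) = mB(\tilde e_1, (\tau - 1)\tilde e_2)$.

Since $\tau\tilde s = \tilde s\sigma^{\epsilon(s)}$, we have $\sN(\tau-1)\tilde e_2 = 0$ and $\sD(\tau-1)\tilde e_2 \equiv \epsilon \cdot e_2 \bmod p^n$. Hence $c(\tau) \equiv -m[e_1,e_2]$, and (iii) follows from \eqref{eq:ei}.

\emph{The primes in $\Sigma$.} Let $Z_i$ be the module of cocycles $G_v \to T_i^G$ whose class lies in $H^1_f$. It is free of finite rank over $\cO$, and does not depend on $\ell$. Applying Lemma \ref{lem:extension}(ii) to a basis gives a linear map
\[ \varsigma_v : Z_1 \otimes Z_2 \to C^1(G_v, V). \]
Choose $n_0$ such that $p^{n_0}\varsigma_v$ takes values in $C^1(G_v,T)$ for all $v \in \Sigma$.

The places above $v$ split in $H'/H$, so the section $s \mapsto \tilde s$ can be chosen $G_v$-equivariant. The restriction $\kappa'_{i,j}$ of $\kappa_i'$ to the subset $\{\tilde s\sigma^j\}$ of $G'$ then lies in $Z_i$, and $\sum_j \kappa'_{i,j} \in p^nZ_i$ by \eqref{eq:normalized}. Put
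\[ t = \sum_{j \bmod p^n} \sum_{i=0}^{p^n-1} i\; \kappa'_{1,i+j} \otimes \kappa'_{2,j}. \]
The computation giving \eqref{eq:leibniz} shows that $t \in p^n(Z_1 \otimes Z_2)$.

By \eqref{eq:c}, the cochain $c - m\varsigma_v(t)$ is a cocycle on $G_v$ whose class lies in $H^1_f$. It has values in $T$, and is congruent to $c$ modulo $p^{n-n_0}$. This proves (ii).
\end{proof}

The dependence of $n_0$ on $\fP$ will do no harm, since $n$ can be taken as large as we wish.

\section{Bounding Selmer groups}

\subsection{Galois images}

Let $\kk$ be either $E$ or $\cO/\fP$, and let $\kk_0$ be $\Qp$ or $\FF_p$ accordingly. Put $R_i = T_i \otimes \kk$. Let $\Omega'$ be the field generated over $H$ by the action on $T_2$ and by the $p$-power roots of the elements of $\mathcal{A}$; it contains $\mu_{p^\infty}$. Let $\Omega = \Omega'(T_1)$. Both fields are Galois over $\QQ$.

The restrictions of $\kappa_1$ and $\kappa_2$ to $G_\Omega$ are $G_\QQ$-equivariant homomorphisms. They take values in
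\begin{align*}
M_1 &= \{a \in R_1^G : a(st) = \chi(t)\,a(s)\} \cong R_1 \otimes \Ind_F^\QQ \chi^{-1}, \\
M_2 &= \{a \in R_2^G : a(st) = \chi(t)^{-1}a(s)\} \cong R_2 \otimes \Ind_F^\QQ \chi,
\end{align*}
where $t$ runs over $\Gal(H/F)$. Put $M_3 = (R_1 \otimes R_2)^*(1)$.

\begin{proposition}\label{prop:image}
The following statements hold for all $\fP$ if $\kk = E$, and for all but finitely many $\fP$ if $\kk = \cO/\fP$.
\begin{enumerate}[(i)]
\item The $\kk[G_\QQ]$-modules $M_1$, $M_2$, $M_3$ are irreducible.
\item The maps $\kappa_i : G_\Omega \to M_i$ are non-zero, and restriction to $G_\Omega$ is injective on $H^1(\QQ, M_3)$.
\item Every $\kk_0[G_\QQ]$-submodule of $M_1 \oplus M_2 \oplus M_3$ is the direct sum of its three projections.
\end{enumerate}
\end{proposition}

\begin{proof}
The extension $\Omega'/\QQ$ is solvable, and $\cG = \Gal(\Omega/\Omega')$ embeds in $\SL(T_1)$. We apply the open image theorems of Momose and Ribet \cite{Momose, Ribet85}, recalled in \cite[\S 7.1]{LLZ}. They show that the Lie algebra of $\cG$ is semisimple and acts absolutely irreducibly on $V_1$, and that $\cG$ contains a conjugate of $\SL_2(\Zp)$ for almost all $\fP$.

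So $\cG$ acts absolutely irreducibly on $R_1$, and contains an element $\gamma_1$ with no non-zero fixed vector. Also $H^0(\cG,R_1) = H^1(\cG,R_1) = 0$. This follows from Lie algebra cohomology if $\kk = E$, and from $-1 \in \cG$ otherwise.

By Serre's theorem \cite[Th\'eor\`eme 3]{Wintenberger}, there is an integer $e \geq 1$, independent of $p$, such that the image of $G_H$ on $T_p(A_1 \times A_2)$ contains the $e$-th power of every homothety. So we may choose $\gamma_0 \in G_H$ acting on $T_1 \oplus T_2$ as a scalar $a \in \Zp^\times$ with $a \ne 1$ in $\kk$. Its cyclotomic character is $a^2$.

(i) The characters $\psi_\fP$ and $\psi_\fP^\iota$ are distinct on $G_H$. For almost all $\fP$ this remains true modulo $\fP$, as one sees on inertia at $p$. The characters $\chi$ and $\chi^\iota$ are distinct on $G_{KF}$, and remain so modulo $\fP$ if $p \ne r$. By Mackey's criterion, $R_2$, $\Ind\chi^{\pm 1}$ and $M_2$ are irreducible. The modules $M_1$ and $M_3$ are then irreducible too, since $\cG$ is absolutely irreducible on one tensor factor and trivial on the other.

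(ii) By Proposition \ref{prop:heegner} and the Mordell--Weil theorem, the Kummer class of $P_i$ in $H^1(H,R_i)$ is non-zero, apart from finitely many $\fP$ in the residual case. Let $\Omega_0 = H(T_1,T_2)$. The element $\gamma_0$ is central in $\Gal(\Omega_0/H)$, and acts by $a$ on $R_i$ and by $a^2$ on the abelian group $\Gal(\Omega/\Omega_0)$. By inflation and restriction, $H^1(\Omega/H, R_i) = 0$. This gives the first statement. For the second, the vanishing of $H^0(\cG,R_1)$ and $H^1(\cG,R_1)$ gives $H^1(\Omega/\QQ, M_3) = 0$.

(iii) The element $\gamma_0$ acts on the three summands by $a$, $a$ and $1$. The element $\gamma_1 - 1$ is invertible on $M_1$ and zero on $M_2$. So the three projections are given by elements of $\kk_0[G_\QQ]$.
\end{proof}

\subsection{The Bloch--Kato Selmer group}

\begin{theorem}\label{thm:main}
Let $f$ be a non-CM newform of weight 2, and let $\psi$ be a Gr\"ossencharacter of $K$ of infinity-type $(-1,0)$ with $\varepsilon_f\varepsilon_\psi = 1$. Then $\Sel_\fP(f,\psi)$ is finite for every $\fP$, and is zero for all but finitely many $\fP$.
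\end{theorem}

\begin{proof}
By Shapiro's lemma we may work over $\QQ$, with the lattice $\Ind_K^\QQ T_\psi \subset V$. Finiteness does not depend on the lattice, and for almost all $\fP$ any two stable lattices are homothetic, by Proposition \ref{prop:image}(i). So it suffices to treat $\Sel(\QQ, T^\vee(1))$.

For $g \in G_\Omega$ we have $\kappa_i((\iota g)^2) = (1+\iota)\kappa_i(g)$. Put
\[ w(g) = \big[(1+\iota)\kappa_1(g), (1+\iota)\kappa_2(g)\big] \in T. \]
We claim that every cocycle $\eta$ representing a class in $\Sel(\QQ,T^\vee(1))$ satisfies
\begin{equation}\label{eq:orthogonal}
2m\, \big\langle w(g),\ \eta(g) - \eta(\iota) \big\rangle = 0 \qquad \text{for all } g \in G_\Omega.
\end{equation}

Choose $n$ so that $p^{n-n_0}$ kills the values of $\eta$. By Chebotarev's theorem, there is a Kolyvagin prime $\ell$ of level $n$ for which $\Fr$ is so close to $\iota g$ that $\eta(\Fr) = \eta(\iota g)$ and $\kappa_i(\Fr^2) \equiv \kappa_i((\iota g)^2) \bmod p^n$.

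The local pairings of $\mathbf{c}_\ell$ with $\eta$ sum to zero. The pairings at the primes $v \ne \ell$ vanish, by Theorem \ref{thm:derivative}(i), (ii) and the orthogonality of the Bloch--Kato conditions. The pairing at $\infty$ is killed by 2. Since $\eta$ is unramified at $\ell$, the pairing there is a unit multiple of $\langle \mathbf{c}_\ell(\tau), \eta(\Fr) \rangle$. Now $\mathbf{c}_\ell(\tau) = -m\,\iota w(g)$ and $\eta(\iota g) = \iota(\eta(g) - \eta(\iota))$, so \eqref{eq:orthogonal} follows.

Suppose that the theorem is false. We choose a non-zero class $\eta \in H^1(\QQ,M_3)$ in one of two ways.
\begin{itemize}
\item If the Selmer group is infinite for some $\fP$, let $\kk = E$ and take a non-zero $\eta \in H^1_f(\QQ, V^*(1))$. Then \eqref{eq:orthogonal} applies to the image of $p^{-j}\eta$ for every $j$.
\item If it is non-zero for infinitely many $\fP$, choose such a $\fP \nmid 2m[H:F]$ for which Proposition \ref{prop:image} holds with $\kk = \cO/\fP$. Take $\eta$ lifting a non-zero Selmer class killed by $\fP$.
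\end{itemize}
In both cases, the polynomial function
\[ (a_1,a_2,a_3) \longmapsto \big\langle [(1+\iota)a_1, (1+\iota)a_2],\ a_3 - \eta(\iota) \big\rangle \]
vanishes on the image of $(\kappa_1,\kappa_2,\eta) : G_\Omega \to M_1 \oplus M_2 \oplus M_3$. That image is a $\Zp$-module, so the function vanishes on its $\kk_0$-span.

By Proposition \ref{prop:image}, this span is a direct sum of three subspaces, which span $M_1$, $M_2$ and $M_3$ over $\kk$. Subtracting the value at $a_3 = 0$ leaves a $\kk$-trilinear form, which must therefore vanish identically. So $[a,a'] = 0$ for all $\iota$-invariant $a \in M_1$ and $a' \in M_2$.

For such $a$ and $a'$, the values $a(1) \in R_1$ and $a'(1) \in R_2$ are arbitrary, and
\[ [a,a'] = [H:F]\,(1-\iota)\big(a(1) \otimes a'(1)\big). \]
Since $\iota$ acts non-trivially on $R_1 \otimes R_2$, we have a contradiction.
\end{proof}

\subsection{Congruent characters}

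Suppose that $p = \fp\fpb$ splits in $K$, with $\fP \mid \fp$, and that $f$ is ordinary at $\fP$. Let $\alpha$ and $\beta$ be the unit and non-unit roots of the Hecke polynomial of $f$ at $p$.

\begin{corollary}\label{cor:congruent}
Let $f$ and $\psi$ be as in Theorem \ref{thm:main}. For all but finitely many such $\fP$ with
\[ \alpha\psi(\fpb) \not\equiv 1 \quad\text{and}\quad \beta\psi(\fpb)/p \not\equiv 1 \bmod \fP, \]
the following holds. Let $\psi'$ be a Gr\"ossencharacter of infinity-type $(-a,0)$, $a \ge 1$, with values in an extension of $L$, and let $\fP'$ be a prime above $\fP$. If $\psi'_{\fP'}/\psi_\fP$ is unramified outside $p$ and congruent to 1 modulo $\fP'$, then $\Sel_{\fP'}(f,\psi') = 0$.
\end{corollary}

\begin{proof}
Extend scalars, and let $A = T_\psi^\vee(1)$ and $A' = T_{\psi'}^\vee(1)$. These have the same $\fP'$-torsion $\bar A$. After discarding finitely many $\fP$, we may assume that $p \nmid N$, that $\Sel(K,A) = 0$ and $H^0(K,\bar A) = 0$, and that $A^{I_v}$ is divisible for all $v \nmid p$. It then suffices to show that the local conditions for $A$ and for $A'$ have the same preimage in each $H^1(K_v,\bar A)$.

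For $v \nmid p$, both preimages are the unramified subgroup. For $v \mid p$, let $A_v^+$ be the part of $A$ with positive Hodge--Tate weights. It is zero for $v = \fp$, and comes from the unramified line of $V_E(f)$ for $v = \fpb$. The same description holds for $A'$, so the residual module $\bar A_v^+$ is the same in both cases.

We have $\alpha\psi(\fp)/p = (\beta\psi(\fpb)/p)^{-1}$. So the two hypotheses give $H^0(K_v, \bar A/\bar A_v^+) = 0$ and $H^2(K_v, \bar A_v^+) = 0$ for both $v$. By the dimension formula for $H^1_f$, the local condition for $A$ is then $H^1(K_v, A_v^+)$, and its preimage is $H^1(K_v, \bar A_v^+)$. The same argument applies to $A'$.
\end{proof}

\appendix

\section{Proof of the reciprocity law}\label{app:reciprocity}

Here we prove Theorem \ref{thm:reciprocity}. Tensor products in this appendix are over $\Zp$.

\subsection{A global class}

Let $S \subset C(\Qb)$ be a non-empty finite Galois-stable set containing the zeros and poles of $h$, and let $U = C - S$. Put $x(s) = \lambda_1(s)$ and $y(s) = \ord_s(h)\lambda_2(s)$, so that $\{\dv h\} = \{x,y\}_S$.

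Let $\tilde T$ be the $p$-adic Tate module of the 1-motive $\mathcal{M} = [\ZZ^S \xrightarrow{x} A_1]$, and let $\cE = \tilde T \otimes T_pA_2$. For each $\fP \mid p$, the extension $\cE_{\kappa_x}$ is a quotient of $\cE$.

The torsors $[p^n]^{-1}\lambda_2$ define a class $\mathbf{y} \in H^1(C, T_pA_2)$. The torsors $[p^n]^{-1}\lambda_1$, pushed out to $\mathcal{M}[p^n]$, are tautologically trivialized along $S$. They define a relative class $\mathbf{x} \in H^1(C,S;\tilde T)$. With $h \in H^1(U,\Zp(1))$, put
\[ \xi = \tr_{C/\QQ}(\mathbf{x} \cup h \cup \mathbf{y}) \in H^1(\QQ,\cE). \]

The image of $\mathbf{x}$ in $H^1(C,S;\Zp^S)$ is, up to sign, the boundary of the tautological section over $S$. So the image of $\xi$ in $H^1(\QQ,(T_pA_2)^S)$ is, up to sign, the residue of $h \cup \mathbf{y}$, which is the Kummer class of $y$. By Lemma \ref{lem:extension}(i), it remains to show that $\xi \in H^1_f(\QQ_v, \cE[1/p])$ for every $v$.

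\subsection{Primes of potentially toric reduction}

If $A_1$ is potentially toric at $v$, every Frobenius eigenvalue in the Weil--Deligne representation of $\cE^*(1)$ has odd weight. So $H^1_f = H^1$ if $v \ne p$, and $H^1_f = H^1_g$ if $v = p$ \cite[\S 3]{BK}.

Suppose that $v = p$. Let $\mathcal{P}$ be the pullback of the Poincar\'e bundle to $U \times A_2^\vee$. The motivic class $h \cup c_1(\mathcal{P})$ is geometrically trivial in \'etale cohomology, because $U$ is affine. Its regulator has a component in $H^1(\Qp, H^1(\overline U,\Qp(1)) \otimes T_pA_2)$. Up to sign, $\xi$ is the image of this component under the map $H^1(\overline U,\Zp(1)) \to \tilde T$ defined by $\mathbf{x}$. \'Etale regulators of arbitrary varieties take values in $H^1_g$, by \cite[Theorem B]{NN}. This settles the toric case.

\subsection{Primes of potentially good reduction}

Membership of $H^1_f$ can be checked over a finite extension $F'/\QQ_v$, with ring of integers $R$ and residue field $k$. We choose $F'$ so that:
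\begin{itemize}
\item the $A_i$ have good reduction;
\item $C$ has a regular semistable model $\cC$, whose components $\Delta$ are smooth and geometrically irreducible;
\item the points of $S$ extend to disjoint sections, with union $\mathcal{S}$;
\item each $\Delta$ meets a section $s_\Delta$ which is disjoint from $\mathcal{S}$.
\end{itemize}
We now normalize $\ord_\Delta$ by a uniformizer of $R$. Cohomology over $R$ and $k$ is flat cohomology.

\begin{lemma}\label{lem:flat}
Restriction gives an isomorphism
\[ H^3(\cC,\mathcal{S};\mu_{p^n}) \cong \bigoplus_\Delta H^3(\Delta,\mu_{p^n}) = \bigoplus_\Delta \ZZ/p^n. \]
The standard basis corresponds to the classes $\theta \cup c_1(s_\Delta)$, where $\theta \in H^1(R,\ZZ/p^n)$ sends Frobenius to 1.
\end{lemma}

\begin{proof}
The groups $H^i(R,\mu_{p^n})$ vanish for $i \ge 2$, and the same holds over finite fields. So we may forget $\mathcal{S}$, and the normalization sequence identifies $H^3(\cC_k,\mu_{p^n})$ with $\bigoplus H^3(\Delta,\mu_{p^n})$. Each summand is $H^1(k, \Pic(\Delta_{\bar k})/p^n) = \ZZ/p^n$, with the stated generator.

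It remains to compare $\cC$ with $\cC_k$. For $v \ne p$ this is proper base change. For $v = p$, apply proper base change to the \'etale complex $[\mathbf{G}_m \xrightarrow{p^n} \mathbf{G}_m]$, whose cohomology sheaves are torsion. Let $\mathcal{U}^a$ be the restriction to $\cC_k$ of the sheaf of units congruent to 1 modulo the $a$-th power of the uniformizer. We must show that $[\mathcal{U}^1 \xrightarrow{p^n} \mathcal{U}^1]$ has no cohomology in degrees $\ge 3$.

For large $a$, Hensel's lemma shows that the $p^n$-th power map is an isomorphism from $\mathcal{U}^a$ onto some $\mathcal{U}^{a'}$. So the complex is quasi-isomorphic to $[\mathcal{U}^1/\mathcal{U}^a \to \mathcal{U}^1/\mathcal{U}^{a'}]$. Its terms are successive extensions of coherent sheaves on a curve, and the vanishing follows.
\end{proof}

By local duality, it suffices to show that $\xi$ pairs to zero with every
\[ \eta \in H^1_f\big(F', \Hom(\tilde T, T_pA_2^\vee)\big). \]
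After multiplying $\eta$ by a power of $p$, we may assume that it comes from an exact sequence of $p$-divisible groups over $R$,
\[ 0 \to A_2^\vee[p^\infty] \to \mathscr{G} \to \mathcal{M}[p^\infty] \to 0. \]
For $v \ne p$ this is clear. For $v = p$, the extension $\eta$ is crystalline with Hodge--Tate weights 0 and 1. It therefore comes from an extension of Breuil--Kisin modules of height one with $p$ inverted \cite{Kisin}. A multiple of that extension is integral. The equivalence between such modules and $p$-divisible groups is exact (\cite{Kisin}, and \cite{Lau} for all $p$), which gives $\mathscr{G}$.

The classes $\mathbf{x}$ and $\mathbf{y}$ extend to $\cC$, since the $\lambda_i$ do. Apply the connecting map of the $p^n$-torsion sequence to $\mathbf{x}$, and take the cup product with $\mathbf{y}$. This gives compatible classes $\zeta_n \in H^3(\cC,\mathcal{S};\mu_{p^n})$, and
\[ \langle \xi,\eta \rangle \equiv \pm\inv\tr(\zeta_n \cup h) \bmod p^n. \]
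By Lemma \ref{lem:flat}, we have $\zeta_n = \sum \zeta_\Delta\, \theta \cup c_1(s_\Delta)$, with $\zeta_\Delta \in \Zp$ independent of $n$. Since $\inv(\theta \cup h(s_\Delta)) = \ord_\Delta(h)$, up to a universal sign, we obtain
\begin{equation}\label{eq:vertical}
\langle \xi,\eta \rangle = \pm\sum_\Delta \ord_\Delta(h)\, \zeta_\Delta.
\end{equation}

Once the trivialization along $\mathcal{S}$ is forgotten, $\mathbf{x}$ and $\mathbf{y}$ are pulled back from $A_1$ and $A_2$. So $\zeta_\Delta$ is the pullback to $\Delta$ of a single class
\[ \zeta \in \varprojlim_n H^3(A_{1,k} \times A_{2,k}, \mu_{p^n}) \otimes \QQ, \]
on which inversion in either factor acts by $-1$.

For a smooth projective variety over $k$, this group is functorially the space of Frobenius coinvariants of $H^2(1)$, because $H^3(1)$ has no Frobenius invariants. Here the cohomology is \'etale if $v \ne p$, and crystalline if $v = p$ \cite[II.5]{Illusie}. So $\zeta$ is represented by an element of $H^1(\bar A_1) \otimes H^1(\bar A_2)(1)$.

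The pullback of such an element to $H^2(\Delta)(1)$ is a linear function of $[\Delta]$. By hypothesis $\sum \ord_\Delta(h)[\Delta] = 0$, so \eqref{eq:vertical} vanishes. This completes the proof of Theorem \ref{thm:reciprocity}.

\section{Growth of Fourier coefficients}

\subsection{A polynomial bound}

The following lemma was used in Proposition \ref{prop:siegel}. The induction follows \cite{Pollack}, with the three circles theorem taking the place of information at the other cusps.

\begin{lemma}\label{lem:growth}
Let $\lambda : \cZ \to \CC$ be additive. Then $\lambda\{Q,\mu\} = O(|\operatorname{disc} Q|^{12})$.
\end{lemma}

\begin{proof}
Let $A(D)$ be the maximum of $|\lambda\{Q,\mu\}|$ for $|\operatorname{disc} Q| \le D$. Let $Q = [a,b,c]$ be a reduced form of discriminant $-D$, with $D$ large. Let $k$ be a power of 2 with $4\sqrt{D} < k \le 8\sqrt{D}$. Fix $\mu$, and put $F_X = \delta^{-1}\lambda\rho\,\Theta_{X,\mu}$ for $X \in k^{-1}\ZZ^2$. The implied constants in $\ll$ will depend only on $N$.

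For $\gamma \in \SL_2(\ZZ)$, let $S_\gamma(\tau) = \max_X \left|(F_X|_2\gamma)(\tau)\right|$. By Proposition \ref{prop:relations}(ii), this is a maximum of finitely many functions, and it depends only on $\Gamma_1(N^2)\gamma$. In particular it has period $N^2$. Writing $y = \operatorname{Im}\tau$, put
\[ B = \sup_{y \ge 1} S_1, \qquad B^* = \max_\gamma \sup_{y \ge 1/2} S_\gamma. \]

We first show that $B^* \ll B$. By the maximum principle, $B^*$ is attained on the segment $\frac{i}{2} + [0,N^2]$. Choose concentric hyperbolic discs $\Delta_0 \subsetneq \Delta_1 \subsetneq \Delta_2$, depending only on $N$, such that $\Delta_0$ lies in $\{y \ge 1\}$ and $\Delta_1$ contains the images of this segment under a set of coset representatives. Then
\[ B^* \ll \max_{\Delta_1} S_1, \qquad \max_{\Delta_2} S_1 \ll B^*, \]
the second because $\Delta_2$ meets finitely many translates of the fundamental domain. The three circles theorem, applied to each $F_X$, gives $B^* \ll B^{\vartheta}(B^*)^{1-\vartheta}$ for some $\vartheta > 0$ depending only on $N$. Hence $B^* \ll B$.

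The coefficient of $\mathbf{e}(t\tau)$ in $F_X$ is at most $B^*e^{\pi t}$, and $t \in k^{-2}\ZZ$. So for $y \ge 1$, the terms with $t > R$ contribute $\ll k^2 e^{-\pi R}B$. This contribution is at most $B/2$ for some $R \ll \log D$.

By \eqref{eq:disc} and $a \le \sqrt{D}$, the terms with $t \le R$ involve at most $D$ symbols, each of discriminant at most $4aR \le D^{2/3}$ in absolute value. Therefore $B \le 2DA(D^{2/3})$.

For $y \le 1$, moving $\tau$ into the fundamental domain gives $S_1(\tau) \le B^*y^{-2}$. Taking $y = 1/c$ shows that the coefficient of $\mathbf{e}(c\tau)$ in $F_{(0,\beta)}$ is $\ll c^2B^*$. Since $k > 4\sqrt{ac}$, Fourier inversion in $\beta$ gives the same bound for $\lambda\{Q,\mu\}$.

Thus $A(D) \le D^4 A(D^{2/3})$ for large $D$, and the lemma follows by iteration.
\end{proof}

\end{document}
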